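\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pO}{{\partial\Omega}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Convergence of the Allen--Cahn equation with a contact angle]
{Convergence of the Allen--Cahn equation \\ to an integral Brakke flow with a contact angle \\ on general smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Allen--Cahn equation on a smooth bounded domain, with a zero Neumann condition or with the Robin condition produced by a contact energy $G$. For initial data with values in $[-1,1]$ and bounded energy, we prove that the discrepancy vanishes up to the boundary and that the energy measures converge to a Brakke flow whose density is quantized on the boundary as well. In the Neumann case the limit is an integral free boundary Brakke flow. The convergence holds whenever $|G'|\le\sqrt{2W}$, which allows every contact angle and complete wetting. It can fail if the right side is multiplied by any constant larger than one.
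\end{abstract}

\maketitle

\section{Introduction}

The equation of Allen and Cahn \cite{AC} describes two phases separated by a thin layer that moves by surface tension. Following Cahn \cite{Ca}, we let the phases interact with the wall of their container and study
\begin{align}
\partial_t u_\ep&=\Delta u_\ep-\frac{W'(u_\ep)}{\ep^2}&&\text{in }\Om\times(0,\infty),\label{ac}\\
\ep\langle\nabla u_\ep,\nu\rangle&=-G'(u_\ep)&&\text{on }\pO\times(0,\infty),\label{bc}\\
u_\ep(\cdot,0)&=u_{\ep,0}&&\text{in }\Om.\label{ic}
\end{align}
Here $\Om\subset\R^n$ is a smooth bounded domain with outer unit normal $\nu$, $W$ is a double-well potential vanishing at $\pm1$, and $G$ is the density of a contact energy. The choice $G\equiv0$ gives the zero Neumann condition. Up to a change of time scale, this is the $L^2$ gradient flow of
\[
E_\ep[u]:=\int_\Om\frac{\ep|\nabla u|^2}{2}+\frac{W(u)}{\ep}\,dx+\int_\pO G(u)\,d\cH^{n-1}.
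\]
A transition layer costs about $\sigma:=\int_{-1}^1\sqrt{2W}\,ds$ per unit area. As $\ep\to0$, the bulk energy should therefore concentrate, with density an integer multiple of $\sigma$, on a hypersurface moving by mean curvature. This hypersurface should meet $\pO$ at the angle $\theta$ given by Young's law
\begin{equation}\label{young}
\sigma\cos\theta=G(1)-G(-1);
\end{equation}
see \cite{Mo2} for minimizers. The central step in justifying this picture is to show that the discrepancy $\ep|\nabla u_\ep|^2/2-W(u_\ep)/\ep$ tends to zero in $L^1$.

Away from the boundary, convergence to an integral flow in the sense of Brakke \cite{B} is due to Ilmanen \cite{I}, Soner \cite{So} and Tonegawa \cite{T}. For $G\equiv0$, Mizuno and Tonegawa \cite{MT} obtained a rectifiable Brakke flow with a generalized right angle condition on strictly convex domains. Kagaya \cite{K} removed the convexity at the price of four further conditions on the initial data: a density ratio bound, a pointwise gradient bound, a pointwise discrepancy bound and compatibility with the boundary condition. Neither paper proves integrality on $\pO$, which is part of Edelen's definition \cite{E} of a free boundary Brakke flow. The question is not vacuous, since layers can accumulate on $\pO$ \cite{MNW,MW}. For time-independent solutions with the Neumann condition it was settled by Li, Parise and Sarnataro \cite{LPS}.

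Less is known for nonconstant $G$. Critical points were studied by Kagaya and Tonegawa \cite{KT}, and the flow by Marshall-Stevens, Takada, Tonegawa and Workman \cite{MTTW}. The latter assume $|G'|\le c\sqrt{2W}$ with $c<1$ and derive a generalized contact angle condition under the hypothesis that the discrepancy does not concentrate on $\pO$. They leave open both this hypothesis and the convergence to an integral Brakke flow.

In the present paper we answer these questions. We assume only that the initial data take values in $[-1,1]$ and have bounded energy, and that $|G'|\le\sqrt{2W}$. We prove that the discrepancy vanishes up to the boundary, determine the possible densities on $\pO$, and establish Brakke's inequality. If $|G'|<\sqrt{2W}$ in $(-1,1)$, the limit interface is integral in $\R^n$, obeys \eqref{young}, and at almost every time has no mass on the part of $\pO$ with negative mean curvature. Taking $G\equiv0$, we recover the main theorems of \cite{K} without the four conditions and with integrality on the boundary. An example shows that $\sqrt{2W}$ cannot be replaced by $c\sqrt{2W}$ for any $c>1$.

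The proofs in \cite{MT,K,LPS} rest on a pointwise bound for the discrepancy and a boundary monotonicity formula. We use neither. The positive part of the discrepancy is treated by blow-up, as in Chen's work on the Neumann problem \cite{Ch}, together with a rigidity lemma for \eqref{bc} in a half-space. The negative part cannot concentrate on $\pO$, because it enters the normal component of the stress tensor with a good sign, and that component is small in thin collars of $\pO$. The stress tensor was tested in such collars by Dai, Fu, Wang and Wang \cite{DFWW} for planar elliptic systems with the Neumann condition. To find the density on $\pO$ we adapt the strong constancy lemma behind Allard's integrality theorem \cite{A2}, and then count layers on a single normal segment.

We mention some other approaches. For \eqref{ac}--\eqref{ic}, convergence is proved in \cite{AM,HM} while a smooth flow exists, and in \cite{HL} under the assumption that no energy is lost in the limit. Brakke flows with boundary conditions have also been constructed without \eqref{ac}: by elliptic regularization in \cite{E,Ta}, and by a time-discrete scheme in a half-space in \cite{Sc}.

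Section \ref{sec:not} fixes notation and Section \ref{sec:main} states the results. Sections \ref{sec:fv}--\ref{sec:den} work at a fixed time. They contain, in order, the first variation formula, the upper bound for the discrepancy, its vanishing, and the computation of the boundary density. The main theorems are proved in Section \ref{sec:proof}.

\section{Notations and basic definitions}\label{sec:not}

\subsection{Basic notations}
Throughout, $n\ge2$. Lebesgue and Hausdorff measures are written $\cL^k$ and $\cH^k$. We put $\cS:=\cH^{n-1}\lfloor_\pO$, and ``a.e.\ on $\pO$'' refers to $\cS$. Convergence of measures on $\overline\Om$ is tested against $C(\overline\Om)$. The trace of $u\in BV(\Om)$ is $\Tr u$. The mean curvature of the boundary is $H:=\dv_\pO\nu$, so that $H>0$ for a ball. A vector field $g$ is \emph{tangential} if $\langle g,\nu\rangle=0$ on $\pO$.

Let $d$ be the distance to $\pO$ and let $N_r:=\{x\in\Om:d(x)<r\}$. Fix $r_0>0$ such that $X(y,s):=y-s\nu(y)$ is a diffeomorphism from $\pO\times[0,2r_0]$ onto $\overline{N_{2r_0}}$ whose Jacobian $J$ lies in $[1/2,2]$. Then $|J(y,s)-1|\le Cs$. In this collar we write
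\[
\pi(X(y,s)):=y,\qquad \nabla^\top u:=\nabla u-\langle\nabla u,\nabla d\rangle\nabla d .
\]
For $0<r\le r_0$ let $\psi_r:=\psi(d/r)$, where $\psi$ is a fixed smooth function with $0\le\psi\le1$, $\psi=1$ on $[0,1/2]$ and $\psi=0$ on $[1,\infty)$.

\subsection{Varifolds}
All varifolds are $(n-1)$-dimensional; see \cite{A1,S}. We identify a hyperplane $S$ with the orthogonal projection onto it, and write $A\cdot B:=\sum A_{ac}B_{ac}$ for matrices. A varifold $V$ has weight $\|V\|$ and first variation $\delta V(g)=\int\nabla g\cdot S\,dV(x,S)$. A measure is \emph{rectifiable} (\emph{integral}) if it is the weight of a rectifiable (integral) varifold, which is then unique. If $\|\delta V\|$ is a Radon measure, the generalized mean curvature vector of $V$ is minus the density, with respect to $\|V\|$, of the absolutely continuous part of $\delta V$.

\begin{thm}\label{gmt}
Let $V$ be a varifold in $\R^n$ such that $\|\delta V\|$ is a Radon measure.
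\begin{itemize}
\item[(1)] {\rm(Allard \cite[5.5(1)]{A1})} If $\limsup_{r\to0}r^{1-n}\|V\|(B_r(x))>0$ for $\|V\|$-a.e.\ $x$, then $V$ is rectifiable.
\item[(2)] {\rm(Menne \cite{Me})} If $V$ is integral, then countably many $C^2$ hypersurfaces cover $\|V\|$-almost all of $\R^n$, and $\|V\|$-a.e.\ on each of them its mean curvature vector equals that of $V$.
\end{itemize}
\end{thm}

\section{Assumptions and main results}\label{sec:main}

\subsection{Assumptions and previous results}
The domain $\Om$ is bounded and has smooth boundary. As in \cite{MT,K}, the potential $W\in C^3(\R)$ satisfies
\begin{itemize}
\item[(W1)] $W\ge0$, with equality exactly at $\pm1$;
\item[(W2)] there is $\gamma\in(-1,1)$ with $W'>0$ in $(-1,\gamma)$ and $W'<0$ in $(\gamma,1)$;
\item[(W3)] there are $\alpha\in(0,1)$ and $\beta>0$ with $W''(s)\ge\beta$ for $\alpha\le|s|\le1$.
\end{itemize}
Put $\Phi(s):=\int_{-1}^s\sqrt{2W}$, so that $\sigma=\Phi(1)$. We always assume that $G\in C^3([-1,1])$, $G'(\pm1)=0$ and $G\ge0$. The last condition is a normalization, since only $G'$ enters \eqref{bc}. The following conditions are assumed only where stated:
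\begin{itemize}
\item[(G1)] $|G'|\le\sqrt{2W}$ in $[-1,1]$;
\item[(G2)] $|G'|<\sqrt{2W}$ in $(-1,1)$.
\end{itemize}
For instance, $G=\sigma+\Phi\cos\theta$ satisfies (G1) for $0\le\theta\le\pi$ and (G2) for $0<\theta<\pi$.

Let $0<\ep_i<1$ with $\ep_i\to0$. Our only hypothesis on the initial data is
\begin{equation}\label{data}
u_{\ep_i,0}\in H^1(\Om),\qquad|u_{\ep_i,0}|\le1,\qquad E_{\ep_i}[u_{\ep_i,0}]\le E_0
\end{equation}
for a constant $E_0$. Standard theory gives a unique solution $u_i\in C([0,\infty);H^1(\Om))\cap C^{2,1}(\overline\Om\times(0,\infty))$ of \eqref{ac}--\eqref{ic} with $|u_i|\le1$. Moreover,
\begin{equation}\label{c2}
\ep_i|\nabla u_i|+\ep_i^2|\nabla^2u_i|\le C(\Om,W,G)\quad\text{in }\overline\Om\times[\ep_i^2,\infty).
\end{equation}
Indeed, $u_i(\ep_ix,\ep_i^2t)$ is bounded and solves the problem with $\ep=1$ in a uniformly smooth domain, so local H\"older and Schauder estimates \cite{LSU} apply. We set
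\begin{gather*}
e_i:=\frac{\ep_i|\nabla u_i|^2}2+\frac{W(u_i)}{\ep_i},\qquad
\xi_i:=\frac{\ep_i|\nabla u_i|^2}2-\frac{W(u_i)}{\ep_i},\qquad
j_i:=-\ep_i\partial_tu_i\nabla u_i,\\
\mu_i^t:=e_i(\cdot,t)\cL^n\lfloor_\Om,\qquad m_i^t:=\mu_i^t+G(u_i(\cdot,t))\cS,\qquad D_i(t):=\int_\Om\ep_i(\partial_tu_i)^2dx .
\end{gather*}
For $\phi\in C^1(\overline\Om\times[0,\infty))$ and $0\le t_1<t_2$, integration by parts and \eqref{bc} give
\begin{equation}\label{local}
m_i^t(\phi)\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\Big(m_i^t(\partial_t\phi)+\int_\Om-\phi\,\ep_i(\partial_tu_i)^2+\langle j_i,\nabla\phi\rangle\,dx\Big)dt .
\end{equation}
Taking $\phi=1$ and then using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{bounds}
m_i^t(\overline\Om)\le E_0,\qquad\int_0^\infty D_i\,dt\le E_0,\qquad\int_{t_1}^{t_2}\!\!\int_\Om|j_i|\,dxdt\le E_0\sqrt{2(t_2-t_1)} .
\end{equation}

The following compactness statement is well known; compare \cite{MT,MTTW}.

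\begin{pro}\label{compact}
Along a subsequence, for every $t\ge0$, $m_i^t$ converges to a measure $m^t$ on $\overline\Om$, and $u_i(\cdot,t)$ converges in $L^1(\Om)$ to a function $u(\cdot,t)\in BV(\Om;\{\pm1\})$.
\end{pro}

\begin{proof}
By \eqref{local} and \eqref{bounds}, the functions $t\mapsto m_i^t(\phi)$ have uniformly bounded variation on bounded intervals for each $\phi\in C^1(\overline\Om)$. Apply Helly's theorem to a countable dense set of $\phi$. Next, $|\nabla\Phi(u_i)|\le e_i$, and $\partial_t\Phi(u_i)$ satisfies the same bound as $j_i$ in \eqref{bounds}. So $\Phi(u_i)$ is precompact in $C([0,T];L^1(\Om))$ for each $T$, with limits in $BV(\Om)$ at each time. Finally, $\Phi$ is strictly increasing and $\int_\Om W(u_i)\,dx\le\ep_iE_0$.
\end{proof}

We fix this subsequence. The interior theory uses only \eqref{ac}, the bound $|u_i|\le1$ and the first two bounds in \eqref{bounds}. It gives the following.

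\begin{thm}[\cite{T}, building on \cite{I,So}]\label{interior}
We have $\xi_i\to0$ in $L^1_{\rm loc}(\Om\times(0,\infty))$, and $\sigma^{-1}m^t\lfloor_\Om$ is integral in $\Om$ for a.e.\ $t>0$.
\end{thm}

\subsection{Main results}
To describe the density on $\pO$, let
\[
Z:=\{s\in[-1,1]:G'(s)^2=2W(s)\}.
\]
For $s\in Z$, put $\iota(s):=\operatorname{sign}G'(s)$ if $|s|<1$, put $\iota(\pm1):=\pm1$, and define
\[
\Gamma(s):=G(s)+|\Phi(\iota(s))-\Phi(s)| .
\]
Thus $\Gamma(s)$ is the energy of the one-dimensional boundary layer that starts from the value $s$ on the wall and tends to $\iota(s)$. Under (G2) there are no such layers except the constants: $Z=\{\pm1\}$ and $\Gamma=G$ on $Z$.

\begin{thm}\label{main1}
Assume {\rm(W1)--(W3)}, {\rm(G1)} and \eqref{data}. Then
\begin{equation}\label{vanish}
\lim_{i\to\infty}\int_0^T\!\!\int_\Om|\xi_i|\,dxdt=0\quad\text{for every }T>0 .
\end{equation}
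For a.e.\ $t>0$, the measure $m^t$ is rectifiable in $\R^n$ and $m^t\lfloor_\pO=\Theta^t\cS$, where for a.e.\ $y\in\pO$ there are $s\in Z$ and an integer $k\ge0$ with
\begin{equation}\label{quant}
\Theta^t(y)=\Gamma(s)+k\sigma,\qquad(-1)^k\iota(s)=\Tr u(y,t).
\end{equation}
\end{thm}

For such $t$, let $V^t$ be the rectifiable varifold with weight $m^t$.

\begin{thm}\label{main2}
Under the assumptions of Theorem \ref{main1}, there is a Borel vector field $h$ on $\overline\Om\times(0,\infty)$ which vanishes on $\pO\times(0,\infty)$ and has the following properties.
\begin{itemize}
\item[(A1)] $\int_0^T\|\delta V^t\|(\R^n)^2\,dt<\infty$ for every $T>0$. For a.e.\ $t$ and every tangential $g\in C^1_c(\R^n;\R^n)$,
\[
\delta V^t(g)=-\int_\Om\langle h,g\rangle\,dm^t .
\]
\item[(A2)] $\int_0^\infty\int_\Om|h|^2\,dm^tdt\le E_0$.
\item[(A3)] For every nonnegative $\phi\in C^1(\overline\Om\times[0,\infty))$ and all $0\le t_1<t_2$,
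\[
m^t(\phi)\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_{\overline\Om}-\phi|h|^2+\langle\nabla\phi,h\rangle+\partial_t\phi\;dm^tdt .
\]
\end{itemize}
\end{thm}

No boundary condition is imposed on $\phi$ in (A3). For free boundary Brakke flows already known to be integral, this extension of the class of test functions is due to Bao \cite{Bao}.

Under (G2) the interface can be separated from the contact energy.

\begin{thm}\label{main3}
Assume in addition {\rm(G2)}, and define $\theta\in(0,\pi)$ by \eqref{young}. Along a subsequence independent of $t$, the following hold for a.e.\ $t>0$.
\begin{itemize}
\item[(B1)] $u_i(\cdot,t)|_\pO$ converges in $L^1(\pO)$ to some $\tilde u^t\in BV(\pO;\{\pm1\})$, and $\mu_i^t\to\mu^t:=m^t-G(\tilde u^t)\cS$.
\item[(B2)] $\sigma^{-1}\mu^t$ is integral in $\R^n$. More precisely, $\mu^t\lfloor_\pO=\sigma k^t\cS$, where $k^t$ is an even integer where $\tilde u^t=\Tr u(\cdot,t)$ and an odd integer elsewhere.
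\item[(B3)] Let $U^t$ be the rectifiable varifold with weight $\mu^t$, and let $\mathbf n$ be the outer conormal of $\{\tilde u^t=1\}$ in $\pO$. There is a finite measure $\Pi^t\ge0$ on $\pO$ such that, for all $g\in C^1_c(\R^n;\R^n)$,
\[
\delta U^t(g)=-\int_\Om\langle h,g\rangle\,d\mu^t+\int_\pO\langle g,\nu\rangle\,d\Pi^t-\sigma\cos\theta\int_{\partial^*\{\tilde u^t=1\}}\langle g,\mathbf n\rangle\,d\cH^{n-2}.
\]
\item[(B4)] $\mu^t(\{y\in\pO:H(y)<0\})=0$.
\end{itemize}
\end{thm}

For a smooth interface of multiplicity one, (B3) says that it meets $\pO$ at the angle $\theta$, measured in the phase $\{u=-1\}$. Since $G\equiv0$ satisfies (G2), Theorems \ref{main1}--\ref{main3} contain the following.

\begin{cor}\label{neumann}
Assume {\rm(W1)--(W3)} and \eqref{data}, and let $G\equiv0$. Then $\{\sigma^{-1}m^t\}_{t\ge0}$ is an integral Brakke flow in $\overline\Om$ with free boundary in $\pO$, in the sense of \cite{E}. The main theorems of \cite{K} hold with the vector field $h_b$ of that paper equal to $h$. In particular, $h_b=0$ on $\pO$.
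\end{cor}

\begin{rk}
Consider complete wetting, $G=\Phi$. Then $Z=[-1,1]$, $\Gamma(-1)=0$, and $\Gamma=\sigma$ on $(-1,1]$. By \eqref{quant}, $\sigma^{-1}m^t$ is again integral in $\R^n$, and its density on $\pO$ is odd exactly where $\Tr u=1$.
\end{rk}

\begin{rk}
Mass on $\pO$ cannot be excluded in general: the stationary Neumann solutions of \cite{MNW} in a ball have any prescribed number of layers at the boundary. We do not decide whether such mass can appear, on the part of $\pO$ where $H\ge0$, when $\mu^0(\pO)=0$. See \cite{MT,Sc} for discussions of that question.
\end{rk}

Our last result shows that the constant in (G1) is optimal.

\begin{thm}\label{main4}
Assume {\rm(W1)--(W3)}, let $\Om$ be the unit disc in $\R^2$, and let $c>1$. There are a function $G$ with $|G'|\le c\sqrt{2W}$ and time-independent solutions $u_i$ of \eqref{ac}--\eqref{bc} satisfying \eqref{data} such that
\[
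\liminf_{i\to\infty}\int_\Om|\xi_i|\,dx>0 .
\]
Moreover, $m_i^t\to\Theta\cS$ for a constant $\Theta$ which is not of the form \eqref{quant}.
\end{thm}

\section{First variation formula}\label{sec:fv}

In Sections \ref{sec:fv}--\ref{sec:den} there is no time variable. Let $0<\ep<1$, and let $u\in C^2(\overline\Om)$ satisfy \eqref{bc}, $|u|\le1$ and $E_\ep[u]\le E_0$. Define $e$, $\xi$, $\mu$, $m$ as before, and put
\[
f:=\Delta u-\frac{W'(u)}{\ep^2},\qquad D:=\int_\Om\ep f^2dx,\qquad\bT:=eI-\ep\nabla u\otimes\nabla u .
\]
On $\pO$ we put
\[
p:=\frac{\ep|\nabla^\top u|^2}2+\frac{2W(u)-G'(u)^2}{2\ep}.
\]
Condition (G1) implies $p\ge0$. The next identity and the first estimate of Lemma \ref{collar} are of the type used in \cite{MT,KT,MTTW}.

\begin{lem}
If $g:\overline\Om\to\R^n$ is Lipschitz, and $C^1$ near $\pO$, then
\begin{equation}\label{stress}
\int_\Om\bT\cdot\nabla g\,dx+\int G(u)\dv_\pO g\,d\cS=\int_\Om\ep f\langle\nabla u,g\rangle\,dx+\int(p+HG(u))\langle g,\nu\rangle\,d\cS .
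\end{equation}
\end{lem}

\begin{proof}
We have $\dv\bT=-\ep f\nabla u$, and \eqref{bc} gives $\bT\nu=p\nu+\nabla^\top G(u)$ on $\pO$. Apply the divergence theorem to $\bT g$ and add the identity
\[
\int G(u)\dv_\pO g\,d\cS=\int HG(u)\langle g,\nu\rangle-\langle\nabla^\top G(u),g\rangle\,d\cS .\qedhere
\]
\end{proof}

\begin{lem}\label{collar}
There is $C=C(\Om,E_0)$ such that, for $0<r\le r_0$,
\begin{gather}
\Big|\int p\,d\cS\Big|\le C(1+\sqrt D),\label{pbound}\\
\int_{N_r}\ep|\nabla^\top u|^2-\xi\,dx\le Cr(1+\sqrt D).\label{collarbound}
\end{gather}
\end{lem}

\begin{proof}
If $g$ is a constant multiple of $\nu$ on $\pO$, the two terms of \eqref{stress} containing $G$ cancel. Also $|\bT|\le Ce$ and $\int_\Om\ep|f||\nabla u|\,dx\le\sqrt{2E_0D}$. Taking for $g$ a fixed smooth extension of $\nu$ gives \eqref{pbound}. Taking $g=(r-d)^+\nabla d$ gives
\[
\int_{N_r}\bT\cdot(\nabla d\otimes\nabla d)\,dx=r\int p\,d\cS+\int_{N_r}(r-d)\big(\bT\cdot\nabla^2d-\ep f\langle\nabla u,\nabla d\rangle\big)dx .
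\]
Since $e=\ep|\nabla u|^2-\xi$, the integrand on the left is $\ep|\nabla^\top u|^2-\xi$. This proves \eqref{collarbound}.
\end{proof}

We associate with $u$ the varifold
\[
V(\phi):=\int_{\Om\cap\{\nabla u\ne0\}}\phi\big(x,(\nabla u)^\perp\big)\,\ep|\nabla u|^2dx+\int\phi(y,{\rm Tan}_y\pO)\,G(u)\,d\cS .
\]
Its weight is $m+\xi\cL^n\lfloor_\Om$, and \eqref{stress} becomes
\begin{equation}\label{fv}
\delta V(g)=\int_\Om\ep f\langle\nabla u,g\rangle+\xi\dv g\,dx+\int(p+HG(u))\langle g,\nu\rangle\,d\cS .
\end{equation}

A sequence $u_i$ of such functions, with $\ep_i\to0$, is called \emph{admissible} if
\[
\sup_i\Big(D_i+\sup_\Om\big(\ep_i|\nabla u_i|+\ep_i^2|\nabla^2u_i|\big)\Big)<\infty .
\]
In Sections \ref{sec:up}--\ref{sec:den}, constants may depend on this supremum and on $E_0,\Om,W,G$, but not on $i$.

\section{Upper bound for the discrepancy}\label{sec:up}

The goal of this section is the following integral bound.

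\begin{pro}\label{positive}
If {\rm(G1)} holds and $u_i$ is admissible, then $\int_\Om\xi_i^+dx\to0$.
\end{pro}

We first show that little energy lies near the wells, adapting an interior argument of \cite{HT}. This does not require (G1).

\begin{lem}\label{tail}
If $u_i$ is admissible, then $\mu_i(\{|u_i|>1-b\})\le Cb$ for $0<b\le1$.
\end{lem}

\begin{proof}
We omit $i$ and may assume $b\le(1-\alpha)/2$. Let $\zeta$ be the continuous function on $[-1,1]$ which is $0$ for $|s|\le\alpha$, equals $W'$ for $|s|\ge1-b$, and is affine on the two remaining intervals. Then $|\zeta|\le Cb$ and $\zeta W'\ge0$, and $|\zeta'(s)|\le Cb$ for $|s|<1-b$. Multiplying the definition of $f$ by $\ep\zeta(u)$ and integrating gives
\[
\int_\Om\ep\zeta'(u)|\nabla u|^2+\frac{\zeta(u)W'(u)}\ep\,dx=-\int_\Om\ep f\zeta(u)\,dx-\int G'(u)\zeta(u)\,d\cS\le Cb .
\]
By (W3) and the energy bound, it follows that
\[
\int_{\{|u|>1-b\}}\beta\ep|\nabla u|^2+\frac{W'(u)^2}{\ep}\,dx\le Cb .
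\]
It remains to note that $W(s)\le CW'(s)^2$ for $\alpha\le|s|\le1$.
\end{proof}

\begin{lem}\label{rigid}
Assume {\rm(G1)}. Let $\Sigma$ be an open half-space, and let $v\in C^1(\overline\Sigma)$ with $|v|\le1$ solve $\Delta v=W'(v)$ in $\Sigma$. Suppose that
\[
\langle\nabla v,\nu\rangle=-G'(v),\qquad|\nabla^\top v|^2+2W(v)-G'(v)^2=0\qquad\text{on }\partial\Sigma .
\]
Then $|\nabla v|^2=2W(v)$ in $\overline\Sigma$.
\end{lem}

\begin{proof}
By (G1), both $|\nabla^\top v|^2$ and $2W(v)-G'(v)^2$ vanish on $\partial\Sigma$. Hence $v$ and $\nabla v$ are constant there. For a vector $a$ parallel to $\partial\Sigma$, the function $w:=v(\cdot+a)-v$ thus has zero Cauchy data, and $|\Delta w|\le C|w|$. Its extension by zero lies in $W^{2,2}_{\rm loc}(\R^n)$ and satisfies the same inequality. Since it vanishes on an open set, it vanishes identically by unique continuation \cite{Ar}. So $v$ depends on one variable, and $|\nabla v|^2-2W(v)$ is constant. Its value on $\partial\Sigma$ is $G'(v)^2-2W(v)=0$.
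\end{proof}

\begin{proof}[Proof of Proposition \ref{positive}]
For $R\ge1$ and $x\in\Om$ put
\[
\omega_{i,R}(x):=\ep_i^{4-n}\int_{\Om\cap B_{R\ep_i}(x)}f_i^2\,d\cL^n+\ep_i^{2-n}\int_{B_{R\ep_i}(x)}p_i\,d\cS .
\]
Since $p_i\ge0$, Fubini's theorem and \eqref{pbound} give $\int_\Om\omega_{i,R}\,dx\le CR^n\ep_i^2$. Therefore
\begin{equation}\label{bad}
\cL^n(\{\omega_{i,R}>1/R\})\le CR^{n+1}\ep_i^2 .
\end{equation}

Fix $\eta>0$. We claim that there is $R$ such that, for all large $i$, $\omega_{i,R}(x)\le1/R$ implies $\ep_i\xi_i(x)\le\eta$. Otherwise, along a subsequence, there are $R_i\to\infty$ and $x_i\in\Om$ with $\omega_{i,R_i}(x_i)\to0$ and $\ep_i\xi_i(x_i)>\eta$. The functions $v_i(z):=u_i(x_i+\ep_iz)$ are bounded in $C^2$. After passing to a subsequence, their domains converge locally smoothly to $\R^n$ or to a half-space, and $v_i\to v$ locally in $C^1$ up to the boundary. The limit satisfies
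\begin{equation}\label{contra}
|\nabla v(0)|^2-2W(v(0))\ge2\eta .
\end{equation}
The first term of $\omega_{i,R_i}(x_i)$ is the integral of $(\Delta v_i-W'(v_i))^2$ over the part of the domain in $B_{R_i}(0)$. Hence $\Delta v=W'(v)$.

If the limit domain is $\R^n$, then \eqref{contra} contradicts Modica's inequality \cite{Mo1}, which states that $|\nabla v|^2\le2W(v)$ for bounded entire solutions. Suppose it is a half-space. The second term of $\omega_{i,R_i}(x_i)$ is the boundary integral of the nonnegative function $(|\nabla^\top v_i|^2+2W(v_i)-G'(v_i)^2)/2$ over $B_{R_i}(0)$. So Lemma \ref{rigid} applies to $v$ and again contradicts \eqref{contra}. The claim follows.

By the claim and \eqref{bad}, $\cL^n(\{\ep_i\xi_i>\eta\})\le C(\eta)\ep_i^2$ for large $i$. The energy bound gives $\cL^n(\{|u_i|\le1-b\})\le C(b)\ep_i$. Since $\xi_i\le e_i\le C/\ep_i$, Lemma \ref{tail} yields
\[
\int_\Om\xi_i^+dx\le Cb+C(b)\eta+C(\eta)\ep_i .
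\]
Let $i\to\infty$, then $\eta\to0$, then $b\to0$.
\end{proof}

\section{Vanishing of the discrepancy}\label{sec:van}

We can now pass from the interior to the closed domain. Let $V_i$ be the varifold associated with $u_i$.

\begin{pro}\label{static}
Assume {\rm(G1)}. Let $u_i$ be admissible, and suppose that $\xi_i\to0$ in $L^1_{\rm loc}(\Om)$.
\begin{itemize}
\item[(1)] We have $\int_\Om|\xi_i|\,dx\to0$.
\item[(2)] Suppose also that $m_i\to m$ and that $m\lfloor_\Om$ is rectifiable. Then $m$ is rectifiable in $\R^n$, and $V_i$ converges to the rectifiable varifold $V$ with weight $m$. Moreover,
\[
\|\delta V\|(\R^n)\le C(\Om,G,E_0)\Big(1+\liminf_{i\to\infty}\sqrt{D_i}\Big).
\]
\end{itemize}
\end{pro}

\begin{proof}
(1) Since $|\xi_i|=-\xi_i+2\xi_i^+$, estimate \eqref{collarbound} gives
\[
\int_{N_r}|\xi_i|\,dx\le Cr+2\int_\Om\xi_i^+dx .
\]
By Proposition \ref{positive} and the interior convergence, $\limsup_i\int_\Om|\xi_i|\,dx\le Cr$. Now let $r\to0$.

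(2) By (1), every subsequential limit $V$ of $V_i$ has weight $m$. From \eqref{fv}, \eqref{pbound} and $p_i\ge0$ we obtain
\[
|\delta V_i(g)|\le C(1+\sqrt{D_i})\sup|g|+\sup|\dv g|\int_\Om|\xi_i|\,dx .
\]
Hence $\|\delta V\|$ is finite. The upper $(n-1)$-density of $m$ is positive $m$-a.e.\ in $\Om$, because $m\lfloor_\Om$ is rectifiable. For $l>0$, the set of points of $\pO$ where this density is at most $l$ has $m$-measure at most $2^{n-1}l\,\cH^{n-1}(\pO)$, by \cite[Theorem 3.2]{S}. So the upper density is positive $m$-a.e.\ on $\pO$ too. By Theorem \ref{gmt}(1), $V$ is rectifiable and hence determined by $m$. Thus the whole sequence converges, and the bound on $\|\delta V\|$ follows.
\end{proof}

\section{Density on the boundary}\label{sec:den}

The next proposition does not assume (G1). This will matter in the proof of Theorem \ref{main4}.

\begin{pro}\label{density}
Let $u_i$ be admissible with $\int_\Om|\xi_i|\,dx\to0$. Suppose that $m_i\to m$ and that $u_i\to u\in BV(\Om;\{\pm1\})$ in $L^1(\Om)$. Let $\Theta$ be the density of the absolutely continuous part of $m\lfloor_\pO$ with respect to $\cS$. Then for a.e.\ $y\in\pO$ there are $s\in Z$ and an integer $k\ge0$ such that
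\[
\Theta(y)=\Gamma(s)+k\sigma,\qquad(-1)^k\iota(s)=\Tr u(y).
\]
If $u_i|_\pO\to\tilde u$ in $L^1(\pO)$, one can take $s=\tilde u(y)$.
\end{pro}

The energy on normal segments converges a priori only weakly, and weak limits do not preserve quantization. The following variant of Allard's strong constancy lemma \cite{A2} will give convergence in measure.

\begin{lem}\label{constancy}
Let $F_i$, $A_i^{ac}$, $Y_i^a$ $(1\le a,c\le n-1)$ be continuous functions on $\R^{n-1}$, supported in a fixed ball, such that in the sense of distributions
\[
\partial_aF_i=\sum_c\partial_cA_i^{ac}+Y_i^a .
\]
Suppose that $\sup_i\|Y_i\|_{L^1}<\infty$ and that $F_i\cL^{n-1}$ converges to a measure $\mathbf F$ whose absolutely continuous part has density $F$. Then for every $\lambda>0$,
\[
\limsup_{i\to\infty}\cL^{n-1}(\{|F_i-F|>\lambda\})\le\frac{C(n)}\lambda\limsup_{i\to\infty}\|A_i\|_{L^1}.
\]
\end{lem}

\begin{proof}
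Let $K$ be the gradient of the fundamental solution of the Laplacian in $\R^{n-1}$. Then
\[
F_i=\sum_aK^a*\partial_aF_i=\mathcal RA_i+\sum_aK^a*Y_i^a ,
\]
where $\mathcal R$ is a sum of second order Riesz transforms. It is of weak type $(1,1)$ by the Calder\'on--Zygmund theorem \cite{St}. Let $\rho_\tau$ be a radial mollifier at scale $\tau$. By the mean value property, $K-K*\rho_\tau$ is supported in $\overline{B_\tau(0)}$, and by scaling its $L^1$ norm is $C\tau$. From
\[
F_i-F_i*\rho_\tau=\mathcal R(A_i-A_i*\rho_\tau)+\sum_a(K^a-K^a*\rho_\tau)*Y_i^a
\]
we therefore get
\[
\cL^{n-1}(\{|F_i-F_i*\rho_\tau|>\lambda/2\})\le\frac{C}{\lambda}\big(\|A_i\|_{L^1}+\tau\|Y_i\|_{L^1}\big).
\]
As $i\to\infty$, $F_i*\rho_\tau\to\mathbf F*\rho_\tau$ uniformly. As $\tau\to0$, $\mathbf F*\rho_\tau\to F$ almost everywhere, and hence in measure. The lemma follows.
\end{proof}

The second lemma counts layers on a segment.

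\begin{lem}\label{line}
Let $v_i\in C^2([0,\ell_i])$, with $\ell_i\ge1$ and $|v_i|\le1$, be bounded in $C^2$. Put $\hat e_i:=(v_i')^2/2+W(v_i)$. Suppose that
\begin{gather*}
v_i'(0)=G'(v_i(0)),\qquad v_i(0)\to s,\qquad v_i(\ell_i)\to w\in\{\pm1\},\\
\int_0^{\ell_i}|(v_i')^2-2W(v_i)|\,dz\to0,\qquad G(v_i(0))+\int_0^{\ell_i}\hat e_i\,dz\to\Theta<\infty .
\end{gather*}
Suppose also that $\int_{\{|v_i|>1-b\}}\hat e_i\,dz\le C\sqrt b$ for all $i$ and all $0<b\le1/2$. Then $s\in Z$, and $\Theta=\Gamma(s)+k\sigma$ for an integer $k\ge0$ with $(-1)^k\iota(s)=w$.
\end{lem}

\begin{proof}
The functions $(v_i')^2-2W(v_i)$ are uniformly Lipschitz and tend to zero in $L^1$. Hence they tend to zero uniformly. Evaluating at $0$ shows $s\in Z$. We also have
\begin{equation}\label{equi}
0\le\hat e_i-|(\Phi\circ v_i)'|=\tfrac12\big(|v_i'|-\sqrt{2W(v_i)}\big)^2\le\tfrac12|(v_i')^2-2W(v_i)| .
\end{equation}

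Fix a small $b>0$, with $|s|<1-b$ if $|s|<1$. For large $i$, $v_i'$ does not vanish on $\{|v_i|\le1-b\}$. So $v_i$ is strictly monotone on each component of $\{|v_i|<1-b\}$, and no component contains $\ell_i$. One component contains $0$ exactly when $|s|<1$. On it $v_i$ runs from $v_i(0)$ to $\iota(s)(1-b)$, since $v_i'(0)$ has the sign of $G'(s)$. On every other component $v_i$ runs from one of the values $\pm(1-b)$ to the other. If $k_{i,b}$ is the number of these other components, then $(-1)^{k_{i,b}}\iota(s)=w$.

On each of them the variation of $\Phi\circ v_i$ is $\sigma_b:=\Phi(1-b)-\Phi(b-1)$. Hence $k_{i,b}$ is bounded independently of $i$ and of small $b$. Integrating \eqref{equi} over $\{|v_i|<1-b\}$ and using the bound on the remaining energy, we obtain
\[
\limsup_{i\to\infty}|\Theta-\Gamma(s)-k_{i,b}\sigma|\le C\sqrt b+C(\sigma-\sigma_b).
\]
The right side tends to zero with $b$, and the $k_{i,b}$ range over a finite set of integers of the required parity.
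\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
By \eqref{collarbound} and the hypothesis on $\xi_i$,
\begin{equation}\label{tangential}
\limsup_{i\to\infty}\int_{N_r}\ep_i|\nabla^\top u_i|^2dx\le Cr .
\end{equation}
For $y\in\pO$ and $0<r\le r_0$, define the energy on a normal segment by
\[
L_i^r(y):=G(u_i(y))+\int_0^re_i(X(y,s))\,ds .
\]

\emph{Step 1.} We show that
\begin{equation}\label{inmeasure}
\lim_{r\to0}\limsup_{i\to\infty}\int\min\{1,|L_i^r-\Theta|\}\,d\cS=0 .
\end{equation}
Let $M_i^r$ be the density of $\pi_\#(\psi_rm_i)$ with respect to $\cS$, that is,
\[
M_i^r(y)=G(u_i(y))+\int_0^r\psi(s/r)\,e_i(X(y,s))J(y,s)\,ds .
\]
Let $M^r$ be the density of the absolutely continuous part of the limit measure $\pi_\#(\psi_rm)$. Then
\begin{equation}\label{compare}
\|M^r-\Theta\|_{L^1(\cS)}\le m(N_r),\qquad\limsup_{i\to\infty}\|L_i^r-M_i^r\|_{L^1(\cS)}\le Cr+m(N_{2r}).
\end{equation}
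Both right sides tend to zero with $r$, since $N_r$ does not contain $\pO$.

Take one of finitely many charts $(y^1,\dots,y^{n-1})$ covering $\pO$, each relatively compact in a larger chart, and write $d\cS=\mathfrak a\,dy$. Extend functions of $y$ to the collar by composition with $\pi$, and let $\partial_a$ be the coordinate vector fields of $(y,d)$. Both $\partial_a$ and $\nabla y^a$ are orthogonal to $\nabla d$. For a test function $\varphi(y)$, the field $g=\psi_r\varphi\,\partial_a$ is tangential, and
\begin{align*}
\bT_i\cdot\nabla g&=\psi_re_i\,\partial_a\varphi-\psi_r\sum_c\ep_i\langle\nabla^\top u_i,\partial_a\rangle\langle\nabla^\top u_i,\nabla y^c\rangle\,\partial_c\varphi+\varphi\,\bT_i\cdot\nabla(\psi_r\partial_a),\\
\dv_\pO g&=\partial_a\varphi+\varphi\dv_\pO\partial_a .
\end{align*}
Insert $g$ in \eqref{stress} and integrate first along normal segments. This gives
\[
\partial_a(\mathfrak aM_i^r)=\sum_c\partial_cA_i^{ac}+Y_i^a
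\]
in the chart, where $A_i$ and $Y_i$ are continuous and
\[
\|A_i\|_{L^1}\le C\int_{N_r}\ep_i|\nabla^\top u_i|^2dx,\qquad\|Y_i\|_{L^1}\le C(r).
\]
Multiplication by a cutoff function of $y$ preserves this form and these bounds. Lemma \ref{constancy} and \eqref{tangential} now give
\[
\limsup_{i\to\infty}\cS(\{|M_i^r-M^r|>\lambda\})\le Cr/\lambda\quad\text{for every }\lambda>0 .
\]
Together with \eqref{compare}, this proves \eqref{inmeasure}.

\emph{Step 2.} We select good segments. After passing to a subsequence, $u_i(X(\cdot,r))\to u(X(\cdot,r))$ in $L^1(\pO)$ for a.e.\ $r$. The trace satisfies
\[
\lim_{r\to0}\frac1r\int_0^r\|u(X(\cdot,s))-\Tr u\|_{L^1(\pO)}\,ds=0 .
\]
Using also \eqref{tangential} and \eqref{inmeasure}, we choose a diagonal subsequence and radii $r_i\to0$ with $\ell_i:=r_i/\ep_i\ge1$ such that, for a.e.\ $y\in\pO$,
\begin{equation}\label{goodline}
\begin{gathered}
L_i^{r_i}(y)\to\Theta(y)<\infty,\qquad u_i(X(y,r_i))\to\Tr u(y),\\
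\int_0^{r_i}\big(|\xi_i|+\ep_i|\nabla^\top u_i|^2\big)(X(y,s))\,ds\to0 .
\end{gathered}
\end{equation}
If $u_i|_\pO\to\tilde u$ in $L^1(\pO)$, we also arrange that $u_i(y)\to\tilde u(y)$ a.e. Next put
\[
R_i(y):=\sum_{l=1}^\infty2^{l/2}\int_0^{r_i}\big(e_i\mathbf 1_{\{|u_i|>1-2^{-l}\}}\big)(X(y,s))\,ds .
\]
Lemma \ref{tail} gives $\int R_i\,d\cS\le C$. By Fatou's lemma, $\liminf_iR_i(y)<\infty$ for a.e.\ $y$.

Fix $y$ with all these properties. Take a subsequence along which $R_i(y)$ is bounded and $u_i(y)$ converges, and set $v_i(z):=u_i(X(y,\ep_iz))$ for $0\le z\le\ell_i$. These functions are bounded in $C^2$ by admissibility, and $v_i'(0)=G'(v_i(0))$ by \eqref{bc}. The remaining hypotheses of Lemma \ref{line} follow from \eqref{goodline} and the bound on $R_i(y)$. That lemma completes the proof.
\end{proof}

\begin{cor}\label{strict}
In Proposition \ref{density}, assume {\rm(G2)}. Then $u_i|_\pO$ converges in $L^1(\pO)$ to a function $\tilde u\in BV(\pO;\{\pm1\})$ which is determined by $m$ and $u$. Almost everywhere on $\pO$,
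\begin{equation}\label{strictquant}
\Theta=G(\tilde u)+k\sigma,\qquad k\in\{0,1,2,\dots\},\qquad(-1)^k=\tilde u\Tr u .
\end{equation}
\end{cor}

\begin{proof}
The function $\Psi(s):=\int_{-1}^s\sqrt{2W-(G')^2}$ is strictly increasing. We have $|\nabla^\top\Psi(u_i)|\le p_i$ and $0\le2W(u_i)-G'(u_i)^2\le2\ep_ip_i$. By \eqref{pbound}, $u_i|_\pO$ is precompact in $L^1(\pO)$, and each limit $\tilde u$ lies in $BV(\pO;\{\pm1\})$. Proposition \ref{density} gives \eqref{strictquant} for each such limit.

Where $\tilde u=\Tr u$, the number $\Theta-G(\Tr u)$ lies in $2\sigma\mathbb Z$. Where $\tilde u\ne\Tr u$ it does not, because $k$ is odd and $|G(1)-G(-1)|<\sigma$. Thus $\Theta$ and $\Tr u$ determine $\tilde u$, and the whole sequence converges.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We return to the solutions of \eqref{ac}--\eqref{ic}, for which $f_i=\partial_tu_i$. Let $V_i^t$ be the varifold associated with $u_i(\cdot,t)$. By \eqref{c2}, for each $t>0$ the functions $u_i(\cdot,t)$ are eventually admissible along any subsequence on which $D_i(t)$ is bounded. Such a subsequence exists for a.e.\ $t$, by \eqref{bounds} and Fatou's lemma. The next lemma removes its dependence on $t$.

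\begin{lem}\label{select}
Let $a_i$ be continuous maps from $(0,\infty)$ to a complete metric space. Suppose that for a.e.\ $t$ there is a point $a(t)$ such that $a_i(t)\to a(t)$ along every subsequence on which $D_i(t)$ is bounded. Then, along one subsequence, $a_i(t)\to a(t)$ for a.e.\ $t$.
\end{lem}

\begin{proof}
We may assume that the metric $\varrho$ is bounded by $1$. For $\Lambda>0$ and a.e.\ $t$,
\[
\varrho(a_i(t),a_{i'}(t))\,\mathbf 1_{\{D_i(t)\le\Lambda,\ D_{i'}(t)\le\Lambda\}}\to0\quad\text{as }i,i'\to\infty .
\]
Since $\cL^1(\{D_i>\Lambda\})\le E_0/\Lambda$, dominated convergence gives
\[
\limsup_{i,i'\to\infty}\int_0^T\varrho(a_i,a_{i'})\,dt\le2E_0/\Lambda\quad\text{for every }T>0 .
\]
So $a_i$ is Cauchy in measure on bounded intervals, and a subsequence converges a.e. Along it we still have $\liminf_iD_i(t)<\infty$ for a.e.\ $t$, which identifies the limit as $a(t)$.
\end{proof}

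\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{interior}, we may pass to a subsequence such that, for a.e.\ $t$, $\xi_i(\cdot,t)\to0$ in $L^1_{\rm loc}(\Om)$ and $m^t\lfloor_\Om$ is rectifiable. For such $t$, apply Propositions \ref{static} and \ref{density} along any subsequence on which $D_i(t)$ is bounded. We find that $m^t$ is rectifiable, so that $m^t\lfloor_\pO\ll\cS$, and that \eqref{quant} holds. Along the same subsequence,
\begin{equation}\label{slices}
\int_\Om|\xi_i(\cdot,t)|\,dx\to0,\qquad V_i^t\to V^t .
\end{equation}
The varifolds supported in $\overline\Om$ with mass at most $2E_0$ form a compact metrizable space. By Lemma \ref{select}, \eqref{slices} therefore holds for a.e.\ $t$ along one subsequence. Dominated convergence gives \eqref{vanish} for this subsequence. The argument can be started from any subsequence, so \eqref{vanish} holds for the whole sequence.
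\end{proof}

From now on we assume that \eqref{slices} holds for a.e.\ $t$.

\begin{proof}[Proof of Theorem \ref{main2}]
We first construct the limit velocity, as in \cite{MR}. Write $dm:=dm^tdt$. By \eqref{bounds}, after passing to a subsequence, $j_i\,dxdt$ converges to a vector measure $j$ on $\overline\Om\times[t_1,t_2]$ for all $0\le t_1<t_2$; the last bound in \eqref{bounds} excludes concentration at any one time. For continuous $\phi\ge0$ and $g$, with integrals over $\Om\times(t_1,t_2)$,
\[
\Big(\iint\phi\langle j_i,g\rangle\Big)^2\le\iint\phi\,\ep_i(\partial_tu_i)^2\cdot\iint\phi|g|^2(e_i+\xi_i).
\]
Since $\mu_i^t\le m_i^t$ and \eqref{vanish} holds, it follows that $j=h\,m$ for some $h\in L^2(m;\R^n)$, and that
\[
\int_{t_1}^{t_2}\!\!\int_{\overline\Om}\phi|h|^2\,dm^tdt\le\liminf_{i\to\infty}\int_{t_1}^{t_2}\!\!\int_\Om\phi\,\ep_i(\partial_tu_i)^2\,dxdt .
\]
This gives (A2). Passing to the limit in \eqref{local} gives (A3).

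Next we show that $h=0$ $m$-a.e.\ on $\pO\times(0,\infty)$. Let $g$ be continuous with compact support in $\overline\Om\times(0,T)$, and put $g_r:=\psi_r(g-\langle g,\nabla d\rangle\nabla d)$. By \eqref{collarbound}, \eqref{bounds} and \eqref{vanish},
\[
\Big|\int\langle h,g_r\rangle\,dm\Big|\le C\limsup_{i\to\infty}\Big(\int_0^T\!\!\int_{N_r}\ep_i|\nabla^\top u_i|^2\,dxdt\Big)^{1/2}\le C\sqrt r .
\]
Letting $r\to0$ shows that the tangential part of $h$ vanishes on the boundary. For the normal part, let $\eta\in C^1_c(\overline\Om\times(0,T))$ and use $\phi_r:=\eta\,\psi_r\,d$ in \eqref{local}. Since $|\phi_r|+|\partial_t\phi_r|\le Cr$, we get
\[
\Big|\int\langle h,\nabla\phi_r\rangle\,dm\Big|\le Cr .
\]
As $r\to0$, the fields $\nabla\phi_r$ stay bounded and converge pointwise to $-\eta\nu\mathbf 1_\pO$. Hence $\langle h,\nu\rangle=0$ on the boundary.

It remains to prove (A1). The bound on $\|\delta V^t\|$ follows from Proposition \ref{static}(2), \eqref{bounds} and Fatou's lemma. Let $\chi\in C_c((0,\infty))$ and $g\in C^1_c(\R^n;\R^n)$. Multiply \eqref{fv} by $\chi(t)$ and integrate in time. By \eqref{slices} and \eqref{vanish},
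\begin{equation}\label{limitfv}
\int\chi\Big(\delta V^t(g)+\int_\Om\langle h,g\rangle\,dm^t\Big)dt=\lim_{i\to\infty}\int\chi\int(p_i+HG(u_i))\langle g,\nu\rangle\,d\cS\,dt .
\end{equation}
The right side is zero for tangential $g$. Using a countable $C^1$-dense set of tangential fields, we obtain (A1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Corollary \ref{strict} and Lemma \ref{select}, applied to the traces in $L^1(\pO)$, give (B1). Then (B2) follows from \eqref{strictquant} and Theorem \ref{interior}.

By (A1), for a.e.\ $t$ the vector measure $\delta V^t+h\,m^t$ annihilates all tangential fields. So there is a finite signed measure $\Pi^t$ on $\pO$ with
\[
\delta V^t(g)=-\int_\Om\langle h,g\rangle\,dm^t+\int\langle g,\nu\rangle\,d\Pi^t+\int HG(\tilde u^t)\langle g,\nu\rangle\,d\cS .
\]
In \eqref{limitfv}, take $\chi\ge0$ and $g=\varphi\nu$ on $\pO$, with $\varphi\ge0$ of class $C^1$. By (B1) and $p_i\ge0$, we get $\int\chi\,\Pi^t(\varphi)\,dt\ge0$. Hence $\Pi^t\ge0$ for a.e.\ $t$. The Gauss--Green formula on $\pO$ and \eqref{young} give
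\begin{align*}
\delta V^t(g)-\delta U^t(g)&=\int G(\tilde u^t)\dv_\pO g\,d\cS\\
&=\int HG(\tilde u^t)\langle g,\nu\rangle\,d\cS+\sigma\cos\theta\int_{\partial^*\{\tilde u^t=1\}}\langle g,\mathbf n\rangle\,d\cH^{n-2}.
\end{align*}
Subtracting this from the previous formula proves (B3).

The set $\partial^*\{\tilde u^t=1\}$ is $\mu^t$-null. So (B3) shows that the generalized mean curvature vector of $U^t$ equals $-\frac{d\Pi^t}{d\mu^t}\nu$ at $\mu^t$-a.e.\ point of $\pO$. On the other hand, Theorem \ref{gmt}(2) applies to $\sigma^{-1}U^t$, and two $C^2$ hypersurfaces have the same mean curvature vector $\cH^{n-1}$-a.e.\ on their intersection. Hence this vector also equals $-H\nu$ at $\mu^t$-a.e.\ point of $\pO$. Therefore $H=d\Pi^t/d\mu^t\ge0$ at these points, which is (B4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
We construct boundary layers that oscillate along the circle at scale $\ep$.

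\emph{Step 1: the contact energy.} Let $a:=(1+\alpha)/2$. Choose $\chi\in C_c^\infty((\alpha,1))$ such that $0\le\chi\le c$, the set $\{\chi=1\}$ is finite, and
\[
\int_a^1(1-\chi)\sqrt{2W}\,ds<0 .
\]
The last condition holds if $\chi=c$ on $[a,a']$ with $a'$ close to $1$. Put $G_0(s):=-\int_s^1\chi\sqrt{2W}$ for $s\in\R$, and let $G:=G_0+c\sigma\ge0$. Then $|G'|\le c\sqrt{2W}$ and $Z$ is finite. Hence there is $\gamma_0>0$ such that no number $\Gamma(s)+k\sigma$, with $s\in Z$ and $k\ge0$ an integer, lies in $(c\sigma,c\sigma+\gamma_0)$.

The solution of $q'=\sqrt{2W(q)}$ with $q(0)=a$ satisfies
\[
G_0(q(0))+\int_0^\infty\frac{(q')^2}2+W(q)\,dz=\int_a^1(1-\chi)\sqrt{2W}\,ds<0 .
\]
By truncation we obtain a Lipschitz function $q_0:[0,\infty)\to[a,1]$, equal to $1$ for large $z$, for which the left side is still negative.

\emph{Step 2: a mountain pass solution.} Let $\widehat W\in C^2(\R)$ agree with $W$ on $[\alpha,1]$ and satisfy $\beta\le\widehat W''\le C$. Let $L\ge1$, to be fixed below, and put $\rho_i:=iL/\pi$, where $\pi$ is now the number. Let $S_i$ be the sector of radius $\rho_i$ and angle $\pi/i$. Its arc $I_i$ has length $L$. The functional
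\[
J_i(v):=\int_{S_i}\frac{|\nabla v|^2}2+\widehat W(v)\,dx+\int_{I_i}G_0(v)\,d\cH^1
\]
is $C^1$ and coercive on $H^1(S_i)$. It satisfies the Palais--Smale condition, since the embeddings into $L^2(S_i)$ and $L^2(I_i)$ are compact.

Use the coordinates $(\vartheta,z)$, where $\vartheta\in(0,L)$ is $\rho_i$ times the polar angle and $z$ is the distance to the arc. On bounded ranges of $z$, the metric converges uniformly to $d\vartheta^2+dz^2$ as $i\to\infty$. We have $J_i(1)=0$ and $|G_0(s)|\le C|s-1|^3$. The trace inequality on $(0,L)\times(0,1)$ thus gives, for large $i$,
\[
J_i(v)\ge\tfrac12\min\{1,\beta\}\|v-1\|_{H^1}^2-C(L)\|v-1\|_{H^1}^3 .
\]
So, on a small ball about $1$ of radius independent of $i$, we have $J_i\ge0$, and $J_i\ge c_L>0$ on its boundary.

Consider the path
\[
v^\lambda:=1-\min\{1,(\lambda-\vartheta)^+\}(1-q_0(z)),\qquad0\le\lambda\le L+1,
\]
from $1$ to $q_0(z)$. In the flat metric, the region $\vartheta\le\lambda-1$ contributes nonpositive energy, the region $\vartheta\ge\lambda$ contributes none, and the remaining strip contributes at most a constant independent of $L$. Hence there is $C_0$, independent of $L$, such that $\max_\lambda J_i(v^\lambda)\le C_0$ and $J_i(v^{L+1})<0$ for large $i$. Fix $L>C_0/\gamma_0$. The mountain pass theorem \cite{AR} gives critical points $v_i$ with
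\begin{equation}\label{level}
c_L\le J_i(v_i)\le C_0 .
\end{equation}
Since $G_0'=0$ outside $(\alpha,1)$, testing with $(v_i-1)^+$ and $(\alpha-v_i)^+$ shows that $\alpha\le v_i\le1$.

\emph{Step 3: the limit.} Extend $v_i$ to the disc of radius $\rho_i$ by even reflections. The extension is a weak solution there, and hence a classical one. Put $\ep_i:=1/\rho_i$ and $u_i(x):=v_i(\rho_ix)$. Then $u_i$ is a time-independent solution of \eqref{ac}--\eqref{bc}, and
\[
E_{\ep_i}[u_i]=2\pi\Big(c\sigma+\frac{J_i(v_i)}L\Big).
\]
By \eqref{level} and \eqref{c2}, the sequence is admissible. Also $u_i\to1$ in $L^1(\Om)$.

For $\phi\in C_c^1(\Om)$, multiply the equation by $\ep_i\phi^2(u_i-1)$ and integrate. On $[\alpha,1]$ we have $W'(s)(s-1)\ge W(s)\ge\beta(1-s)^2/2$. It follows that
\[
\mu_i(\phi^2)\le C\ep_i\int_\Om(1-u_i)|\nabla u_i|\,dx\le C\ep_i .
\]
So every limit of $m_i$ is supported on the circle. It is rotation invariant, because $m_i$ is invariant under rotation by $2\pi/i$. Along a subsequence, therefore, $m_i\to\Theta\cS$, and \eqref{level} gives
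\[
c\sigma<\Theta\le c\sigma+C_0/L<c\sigma+\gamma_0 .
\]
Thus $\Theta$ is not of the form \eqref{quant}. By Proposition \ref{density}, $\int_\Om|\xi_i|\,dx$ cannot tend to zero along any further subsequence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} H. Abels and M. Moser, \emph{Convergence of the Allen--Cahn equation with a nonlinear Robin boundary condition to mean curvature flow with contact angle close to $90^\circ$}, arXiv:2105.08434.

\bibitem{A1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{A2} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986), 1--28.

\bibitem{AC} S. M. Allen and J. W. Cahn, \emph{A microscopic theory for antiphase boundary motion and its application to antiphase domain coarsening}, Acta Metall. \textbf{27} (1979), 1085--1095.

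\bibitem{AR} A. Ambrosetti and P. H. Rabinowitz, \emph{Dual variational methods in critical point theory and applications}, J. Funct. Anal. \textbf{14} (1973), 349--381.

\bibitem{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{Bao} Y. Bao, \emph{Some foundational results for free boundary Brakke flows}, arXiv:2606.14021.

\bibitem{B} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{Ca} J. W. Cahn, \emph{Critical point wetting}, J. Chem. Phys. \textbf{66} (1977), 3667--3672.

\bibitem{Ch} X. Chen, \emph{Global asymptotic limit of solutions of the Cahn--Hilliard equation}, J. Differential Geom. \textbf{44} (1996), 262--311.

\bibitem{DFWW} Z. Dai, H. Fu, H. Wang and W. Wang, \emph{Boundary asymptotics for two-dimensional vectorial Allen--Cahn systems}, arXiv:2609.00739.

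\bibitem{E} N. Edelen, \emph{The free-boundary Brakke flow}, J. Reine Angew. Math. \textbf{758} (2020), 95--137.

\bibitem{HL} S. Hensel and T. Laux, \emph{BV solutions for mean curvature flow with constant contact angle: Allen--Cahn approximation and weak-strong uniqueness}, arXiv:2112.11150.

\bibitem{HM} S. Hensel and M. Moser, \emph{Convergence rates for the Allen--Cahn equation with boundary contact energy: the non-perturbative regime}, arXiv:2112.11173.

\bibitem{HT} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 49--84.

\bibitem{I} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. \textbf{38} (1993), 417--461.

\bibitem{K} T. Kagaya, \emph{Convergence of the Allen--Cahn equation with a zero Neumann boundary condition on non-convex domains}, Math. Ann. \textbf{373} (2019); arXiv:1710.00526.

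\bibitem{KT} T. Kagaya and Y. Tonegawa, \emph{A singular perturbation limit of diffused interface energy with a fixed contact angle condition}, Indiana Univ. Math. J. \textbf{67} (2018); arXiv:1609.00191.

\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov and N. N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{LPS} M. Li, D. Parise and L. Sarnataro, \emph{Boundary behavior of limit-interfaces for the Allen--Cahn equation on Riemannian manifolds with Neumann boundary condition}, Arch. Ration. Mech. Anal. \textbf{248} (2024); arXiv:2312.07210.

\bibitem{MNW} A. Malchiodi, W.-M. Ni and J. Wei, \emph{Boundary-clustered interfaces for the Allen--Cahn equation}, Pacific J. Math. \textbf{229} (2007), 447--468.

\bibitem{MW} A. Malchiodi and J. Wei, \emph{Boundary interface for the Allen--Cahn equation}, J. Fixed Point Theory Appl. \textbf{1} (2007), 305--336.

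\bibitem{MTTW} K. Marshall-Stevens, M. Takada, Y. Tonegawa and M. Workman, \emph{Gradient flow of phase transitions with fixed contact angle}, arXiv:2411.17979.

\bibitem{Me} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. \textbf{23} (2013), 709--763.

\bibitem{MT} M. Mizuno and Y. Tonegawa, \emph{Convergence of the Allen--Cahn equation with Neumann boundary conditions}, SIAM J. Math. Anal. \textbf{47} (2015), 1906--1932.

\bibitem{Mo1} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.

\bibitem{Mo2} L. Modica, \emph{Gradient theory of phase transitions with boundary contact energy}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{4} (1987), 487--512.

\bibitem{MR} L. Mugnai and M. R\"oger, \emph{The Allen--Cahn action functional in higher dimensions}, Interfaces Free Bound. \textbf{10} (2008), 45--78.

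\bibitem{Sc} A. Scapin, \emph{On the existence of canonical multi-phase free boundary Brakke flows: a case study}, arXiv:2606.29906.

\bibitem{S} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{So} H. M. Soner, \emph{Ginzburg--Landau equation and motion by mean curvature, I, II}, J. Geom. Anal. \textbf{7} (1997), 437--475, 477--491.

\bibitem{St} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{Ta} K. Tashiro, \emph{Existence of weak mean curvature flow with prescribed contact angle via elliptic regularization}, arXiv:2410.12283.

\bibitem{T} Y. Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. \textbf{33} (2003), 323--341.

\end{thebibliography}

\end{document}
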